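\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\un}{\diamondsuit}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\real}{\operatorname{Re}}

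\begin{document}

\title{Weinstein manifolds fibered in pairs of pants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Weinstein manifold whose complex tangent bundle is stably trivial. We prove that, after subcritical handles are attached, $X$ has a Lefschetz fibration whose fiber is a finite abelian cover of the pair of pants and whose vanishing cycles are given by words in a standard finite set of Dehn twists. This provides each such $X$ with an explicit homological mirror. It also yields, in each dimension at least four, an algebraic characterization of the dg categories that occur as their wrapped microlocal sheaves, or equivalently as their wrapped Fukaya categories.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has two goals. The first is to present Weinstein manifolds of any dimension by finite lists of words in standard Dehn twists. The second is to use these presentations to determine which dg categories arise from them.

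Nadler \cite{N} defined wrapped microlocal sheaves and computed them for pairs of pants, with the expectation that pairs of pants would serve as building blocks. Ganatra--Pardon--Shende \cite{GPS3} identified wrapped microlocal sheaves with the wrapped Fukaya category. The computation was carried out in Floer theory by Lekili--Polishchuk \cite{LP}, and extended to hypersurfaces in tori by Gammage--Shende \cite{GS}. These manifolds are algebraic and very special. We show that covers of pairs of pants nevertheless control all Weinstein manifolds of two real dimensions more, under one topological hypothesis.

\subsection{Lefschetz fibrations with standard fibers}

By a \emph{framing} of a Weinstein domain we mean a stable trivialization of its complex tangent bundle. Framings exist on smooth affine complete intersections, on $D^*Q$ whenever $TQ\otimes \C$ is stably trivial, and on all Weinstein domains of dimension four or six with $c_1=0$.

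Giroux--Pardon \cite{GP} proved that every Weinstein domain is the total space $|F;V_1,\dots,V_r|$ of a Lefschetz fibration. Here $F$ is some Weinstein domain and the $V_j\subset F$ are some Lagrangian spheres. In high dimensions these data are no easier to list than the original domain. We will replace them by standard ones.

For $m\geq 2$, consider the Laurent polynomial
\[
w_m=z_1^m+\cdots+z_n^m+(z_1\cdots z_n)^{-m}:(\C^\times)^n\longrightarrow \C .
\]
Its fiber $P_m=w_m^{-1}(0)$ is a finite abelian cover of the $(n-1)$-dimensional pair of pants. There are $(n+1)m^n$ critical points, all nondegenerate. Fix a distinguished basis of vanishing cycles $L_\alpha\subset P_m$, with Dehn twists $\tau_\alpha$. By a \emph{word} we mean a Lagrangian sphere of the form
\[
\tau_{\alpha_1}^{\pm1}\cdots\tau_{\alpha_\ell}^{\pm1}(L_\beta)\subset P_m .
\]
Up to Hamiltonian isotopy, the set of words does not depend on the basis.

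\begin{thm}[Theorem \ref{thm:words} below]\label{intro:words}
A Weinstein domain $X$ of dimension $2n$ admits a framing if and only if, after attaching subcritical handles, it becomes Weinstein homotopic to
\[
|P_m;V_1,\dots,V_r|
\]
for some $m$ and some words $V_1,\dots,V_r$.
\end{thm}

Subcritical handles have no effect on the wrapped Fukaya category. They cannot be omitted from the statement: for $n\geq 3$ every such total space has abelian fundamental group.

\begin{remark}
For Stein surfaces, presentations with standard fibers go back to Loi--Piergallini \cite{LoP} and Akbulut--Ozbagci \cite{AO}. In higher dimensions, Seidel \cite{Se} and Casals--Murphy \cite{CM} compute with Dehn twist words for manifolds that come with algebraic equations. Theorem \ref{intro:words} says that such descriptions exist without equations. A different combinatorial model, through arboreal skeleta, is due to \'Alvarez-Gavela--Eliashberg--Nadler \cite{AGEN}.
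\end{remark}

\subsection{Mirror symmetry for framed Weinstein manifolds}

The mirror of $P_m$ is the union of coordinate hyperplanes
\[
D_m=[\{x_0\cdots x_n=0\}/\mu_m^n]\subset Y_m=[\PP^n/\mu_m^n].
\]
The line bundles $\cO(-j)\otimes\chi$, for $0\leq j\leq n$ and $\chi$ a character of $\mu_m^n$, restrict to spherical objects on $D_m$. Let $\cS_m\subset \Perf(D_m)$ be their orbit under shifts and under the group generated by their spherical twists.

Given a list $S_\bullet=(S_1,\dots,S_r)$ in $\cS_m$, consider the one-sided twisted complexes
\[
M_1\otimes S_1\oplus\cdots\oplus M_r\otimes S_r,
\]
with the $M_j$ complexes of vector spaces. Let $\cT^\un(S_\bullet)$ be the dg category of those that are \emph{acyclic}. Let $\cT^w(S_\bullet)$ be its compact objects, and let $\cT(S_\bullet)$ consist of the objects with all $M_j$ perfect. The category $\cT^w(S_\bullet)$ is an explicit quotient of modules over a directed algebra (Lemma \ref{lem:quotient}).

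Following \cite{N}, write $\mu\Sh^\un(X)$, $\mu\Sh^w(X)$ and $\mu\Sh(X)$ for large, wrapped and traditional microlocal sheaves on the skeleton of a framed Weinstein domain, with complex coefficients.

\begin{thm}[Theorem \ref{thm:mirror} below]\label{intro:mirror}
Let $n\geq 2$. For each framed Weinstein domain $X$ of dimension $2n$, there are an $m$, a list $S_\bullet$ in $\cS_m$, and equivalences
\[
\mu\Sh^\un(X)\simeq \cT^\un(S_\bullet),\qquad
\mu\Sh^w(X)\simeq \cT^w(S_\bullet),\qquad
\mu\Sh(X)\simeq \cT(S_\bullet).
\]
Conversely, every list in every $\cS_m$ arises from such an $X$.
\end{thm}

Thus the split-closed wrapped Fukaya categories of framed Weinstein $2n$-manifolds are \emph{exactly} the categories $\cT^w(S_\bullet)$. The description involves only line bundles on $n+1$ hyperplanes and spherical twists.

\begin{remark}
We do not treat Weinstein domains without a framing. The list $S_\bullet$ is far from unique, and we do not give a set of moves relating two lists for the same $X$.
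\end{remark}

\subsection{Lagrangian spheres as vanishing cycles}

Donaldson \cite{D} asked whether Lagrangian spheres in algebraic varieties are vanishing cycles of complex degenerations. The geometric heart of this paper is a stable affine form of this statement. Recall from \cite{EGL} that a Lagrangian is \emph{regular} if, up to Weinstein homotopy, it is the zero-section of a Weinstein subdomain.

\begin{thm}[Theorem \ref{thm:vanishing} below]\label{intro:vanishing}
Let $\Omega$ be a polynomially convex Stein domain in a smooth algebraic hypersurface of $\C^n$. Let $V_1,\dots,V_r\subset\Omega$ be regular Lagrangian spheres along which the framing of $\Omega$ is homotopically standard. Then for large $m$, the domain $\Omega$ is, up to homotopy, a Weinstein subdomain of $P_m$ in such a way that every $V_j$ is a word.
\end{thm}

Here is an outline of the proof. A sphere in a hypersurface of $\C^n$ is subcritical in $\C^n$. So Gromov's $h$-principle moves it to the real sphere in the quadric through isotropic embeddings. We then find a path of polynomials whose zero sets contain the moving sphere. Along the path the sphere need not be polynomially convex, so we cannot approximate a local defining function by polynomials. We can, however, approximate its product with a high power of a peak function. Regularity gives polynomial convexity at the start of the path, and this allows us to remove the peak function there. Finally the quadric degenerates to a node. Theorem \ref{intro:words} follows by induction on dimension, with \cite{GP} supplying the spheres.

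Peak functions along isotropic submanifolds are due to Duval--Sibony \cite{DS}; see also \cite{AGM}. The passage from vanishing paths to a holomorphic disc of polynomials is Rudolph's idea \cite{R}. For curves, Portilla Cuadrado--Salter \cite{PS} characterize vanishing cycles by framings. Other related work includes Lagrangian spheres as matching cycles \cite{AMP}, Lagrangians in hypersurfaces of large degree \cite{Ga}, algebraic approximation of Stein domains \cite{DLS}, and maximal Weinstein domains \cite{L}.

\section{The $B$-model}

\subsection{Preliminaries}

All dg categories are $\C$-linear, and all functors are derived. Small dg categories and their quotients are replaced by their split-closed pretriangulated envelopes. We write $\Mod\cA$ for right modules over $\cA$.

Fix $n\geq2$. The stack $Y_m$ is the smooth toric stack with stacky rays $me_1,\dots,me_n$ and $-m(e_1+\cdots+e_n)$. Its toric boundary $i:D_m\to Y_m$ is anticanonical. Hence $\Perf(D_m)$ is proper and Calabi--Yau of dimension $n-1$. We call the exceptional collection
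\[
\cO(-j)\otimes\chi,\qquad 0\leq j\leq n,\quad \chi\in\Hom(\mu_m^n,\C^\times),
\]
the \emph{Beilinson collection}. Its restriction to $D_m$ generates the set $\cS_m$ as in the introduction.

\subsection{Acyclic twisted complexes}

Given $S_1,\dots,S_r\in\Perf(D_m)$, let $\cA=\cA(S_\bullet)$ be the directed dg category with objects $1,\dots,r$ and
\[
\cA(a,b)=\Hom(S_a,S_b)\ \ (a<b),\qquad \cA(a,a)=\C,\qquad \cA(a,b)=0\ \ (a>b).
\]
An $\cA$-module $M$ is the same thing as a one-sided twisted complex $\bigoplus M_j\otimes S_j$. Its total complex defines a functor
\[
\Tot:\Mod\cA\longrightarrow\QCoh(D_m),\qquad \Tot(M)=M\otimes_\cA S_\bullet .
\]
By definition, $\cT^\un(S_\bullet)$ is the kernel of $\Tot$. Introduce the perfect modules $N_j=\Hom(S_\bullet,S_j)$.

\begin{lemma}\label{lem:quotient}
The category $\cT^\un(S_\bullet)$ is compactly generated, and
\[
\cT^w(S_\bullet)\simeq \Perf\cA/\langle N_1,\dots,N_r\rangle .
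\]
The proper modules over $\cT^w(S_\bullet)$ form the category $\cT(S_\bullet)$.
\end{lemma}

\begin{proof}
The object $\Tot(M)$ is a colimit of shifts of the compact objects $S_j$. So it vanishes if and only if $M\otimes_\cA\Hom(S_j,S_\bullet)=0$ for all $j$. By the Calabi--Yau property, the left module $\Hom(S_j,S_\bullet)$ is a shift of the linear dual of $N_j$. The condition therefore reads $\Hom(\mathbb S^{-1}N_j,M)=0$, where $\mathbb S$ is the Serre functor of the smooth and proper category $\cA$.

The right orthogonal to a set of compact objects is the category of modules over the quotient by them. The autoequivalence $\mathbb S$ identifies this quotient with the one stated. A module over the quotient is proper if and only if it is perfect over $\C$ on the generators $1,\dots,r$. By directedness this holds if and only if all $M_j$ are perfect.
\end{proof}

\section{The Weinstein $A$-model}

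\subsection{Setup}

We use the language of \cite{CE}. A \emph{Weinstein subdomain} is a compact domain along whose boundary the Liouville field points outward. One can choose the Lyapunov function so that it is a sublevel set. The ambient domain is then obtained from it by attaching Weinstein handles.

Along a smooth family of Liouville domains $W_s$, Moser's argument identifies the completions by exact symplectomorphisms \cite[Proposition 11.8]{CE}. A closed exact Lagrangian in $W_0$ thus determines one in $W_1$, up to Hamiltonian isotopy, to which we say it is \emph{carried}. Homotopic paths give the same result. If $V_s\subset W_s$ is a smooth family of exact Lagrangians, then $V_0$ is carried to $V_1$. Lagrangian spheres always come with a parametrization, taken up to isotopy and the orthogonal group.

A \emph{potential} on a Stein domain is a strictly plurisubharmonic function $\psi$ having the boundary as its regular maximal level set. It defines the Liouville form $-d^c\psi$. Potentials form a convex set, and generic paths of potentials give Weinstein homotopies.

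\begin{lemma}\label{lem:extend}
Let $K$ be a holomorphically convex compact set in the interior of a Stein domain. Any strictly plurisubharmonic function $\varphi$ defined near $K$ agrees near $K$ with a potential. Similarly, if $K\subset \C^N$ is polynomially convex, then $\varphi$ agrees near $K$ with a strictly plurisubharmonic function on $\C^N$ which equals $c|z|^2+c'$ outside a compact set.
\end{lemma}

\begin{proof}
Choose a cutoff $\chi$ equal to $1$ on a neighborhood $U$ of $K$. By convexity of $K$, there is a plurisubharmonic function $\sigma\geq0$ which vanishes near $K$ and is strictly plurisubharmonic outside $U$. For large $C$, the function $\chi\varphi+C\sigma$ is strictly plurisubharmonic on any given compact set. Take its regularized maximum with a steep convex function of a fixed potential, or of $|z|^2$.
\end{proof}

In each case the set of extensions is convex. So by a partition of unity, extensions can be chosen smoothly in families.

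\subsection{Lefschetz fibrations}

Let $F$ be a Weinstein domain of dimension $2n-2$, and $V_1,\dots,V_r\subset F$ exact Lagrangian spheres. The Weinstein domain $|F;V_1,\dots,V_r|$ is obtained from $F\times D^2$ by attaching critical handles along Legendrian lifts of the $V_j$ near successive fibers of $F\times\partial D^2$. Its homotopy class is unchanged when the spheres are carried along a homotopy of $F$.

A \emph{Stein Lefschetz fibration} is a holomorphic map $Z\to D^2$ from a Stein domain with corners, with the following properties. Its critical points are nondegenerate and interior. The horizontal boundary is the zero set of a strictly plurisubharmonic function, and the map is a submersion on it.

\begin{thm}[Giroux--Pardon {\cite[Theorems 1.5, 1.10 and \S6]{GP}}]\label{thm:GP}
Every Weinstein domain is homotopic to the total space of a Stein Lefschetz fibration, with its corners smoothed. Such a total space is homotopic to $|F;V_1,\dots,V_r|$, where $F$ is a smooth fiber and the $V_j$ are the vanishing cycles along a distinguished system of paths.
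\end{thm}

Call a Lagrangian sphere \emph{regular} if some Weinstein homotopy carries it to the zero-section of a subdomain $D^*S^{n-1}$. This property is invariant under Weinstein homotopy, and it persists in any larger Weinstein domain. The following observation is well known; compare \cite{EGL}.

\begin{lemma}\label{lem:regular}
The vanishing cycles of a Stein Lefschetz fibration are regular.
\end{lemma}

\begin{proof}
Choose coordinates $y$ at a critical point in which the map is $\sum y_i^2$. By the proof of Lemma \ref{lem:extend}, we may take the plurisubharmonic function on $Z$ to equal $|y|^2$ near this point. In a nearby fiber, the set $\{|y|\leq\epsilon\}$ is then a subdomain $D^*S^{n-1}$ whose zero-section is the vanishing cycle. Now move along the vanishing path.
\end{proof}

\begin{lemma}\label{lem:enlarge}
If $F\subset F'$ is a Weinstein subdomain, then $|F';V_1,\dots,V_r|$ is obtained from $|F;V_1,\dots,V_r|$ by attaching subcritical handles.
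\end{lemma}

\begin{proof}
The domain $F'\times D^2$ is obtained from $F\times D^2$ by attaching handles of index at most $n-1$ along $\partial F\times D^2$. The critical handles are attached along a disjoint region, so they may be attached first.
\end{proof}

\subsection{Framings}

The smooth part of a hypersurface $H=\{q=0\}\subset\C^{k+1}$ is framed by the isomorphism $TH\oplus\C\simeq\C^{k+1}$ that sends $1$ to a vector $\nu$ with $dq(\nu)=1$. Hypersurfaces in a torus are framed in the same way, using the invariant trivialization of the tangent bundle of the torus.

Our model is the quadric $\{q_Q=0\}$, where $q_Q=\sum_{i=1}^{k+1}z_i^2-1$, with its real sphere $v_Q:S^k\to\C^{k+1}$. If $v:S^k\to F$ is a Lagrangian sphere in a framed domain, then $TS^k\otimes\C\simeq v^*TF$ acquires a stable trivialization. Comparing it with the trivialization in the model gives a map to the stable unitary group,
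\[
\gamma_v:S^k\longrightarrow U .
\]
By a \emph{filling} of $v$ we mean an extension of $\gamma_v$ over the disc, up to homotopy.

A Lefschetz handle is modeled on the hypersurface $\{\sum z_i^2=t\}\subset\C^{k+1}\times\C$, whose framing restricts to that of the quadric. Thus a framing of $|F;V_1,\dots,V_r|$ amounts to a framing of $F$ together with fillings of the $V_j$. Likewise, a vanishing cycle in a family of framed hypersurfaces has a canonical filling.

\subsection{Polynomial domains}

\begin{defn}
A \emph{polynomial domain} in $\C^{k+1}$ is a polynomially convex Stein domain $\Omega\subset\{q=0\}$, where $q$ is a polynomial with $dq\neq0$ on $\Omega$. We give it the framing defined by $q$.
\end{defn}

Every potential on $\Omega$ extends to a strictly plurisubharmonic function on $\C^{k+1}$. Indeed, pull it back by a local holomorphic retraction, add $C|q|^2$, and apply Lemma \ref{lem:extend}. By the Oka--Weil theorem, functions holomorphic near $\Omega$ are limits of polynomials. Hence sublevel sets of potentials on $\Omega$ are polynomially convex.

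The next lemma is the only place where regularity is used.

\begin{lemma}\label{lem:convex}
Let $V$ be a regular Lagrangian sphere in a polynomial domain $\Omega$. Then a path of potentials carries $V$ to an exact Lagrangian sphere $V'\subset\Omega$ that is polynomially convex.
\end{lemma}

\begin{proof}
Let $k=\dim V$. For $k=0$ there is nothing to prove. We use three results of \cite{CE}, each valid after reparametrizing the target of the functions.
\begin{enumerate}
\item Given a Weinstein homotopy starting at a Stein structure, a diffeotopy turns its Lyapunov functions into potentials for the fixed complex structure. The original path and the resulting Stein path are homotopic through Weinstein structures with the same Lyapunov functions, relative to the initial point \cite[Theorem 15.2]{CE}.
\item An isotropic isotopy of an attaching sphere in a regular level set is realized by a deformation of the potential that creates no critical points \cite[Proposition 10.1]{CE}.
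\item The union of a sublevel set with the stable disc of the next critical point has arbitrarily small neighborhoods that are sublevel sets of potentials \cite[Theorem 8.5]{CE}.
\end{enumerate}

By regularity, some Weinstein homotopy ends at a structure of the following kind. Its two lowest critical points are a minimum and a point of index $k$, and $V$ is carried to the closure of the stable manifold of the latter. This manifold meets a small sphere around the minimum in the standard Legendrian unknot.

Apply (1), and let $\psi'$ be the final potential. We may arrange that $\psi'=|y|^2$ in holomorphic coordinates near the minimum. The Weinstein structure of $\psi'$ is joined to the previous one through structures with the same Lyapunov function, which we may take to be standard near the minimum. Along this deformation the attaching sphere of the index $k$ point moves by a Legendrian isotopy. So for $\psi'$ it comes with an isotopy to the real unknot. By (2), we can modify $\psi'$ so that it \emph{is} the real unknot.

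The closure $V'$ of the stable manifold is now a smooth sphere, on which the Liouville form vanishes. Straightening the attaching spheres in the same way along the deformation, now among Weinstein structures, gives a family of Lagrangian spheres ending at $V'$. Thus $V$ is carried to $V'$ by the path of potentials.

Finally, apply (3) to smaller and smaller balls around the minimum. This exhibits $V'$ as an intersection of sublevel sets of potentials, so $V'$ is polynomially convex.
\end{proof}

\section{Spheres in moving hypersurfaces}

\subsection{Markings}

\begin{defn}
A \emph{marking} of a polynomial $q$ on $\C^{k+1}$ is a pair $(v,\psi)$ as follows. The map $v:S^k\to\{q=0\}$ is a smooth embedding along which $dq\neq0$. The function $\psi$ is strictly plurisubharmonic on $\C^{k+1}$. The form $v^*d^c\psi$ is exact.
\end{defn}

So a marking is an exact Lagrangian sphere in the hypersurface, together with the Liouville form that makes it so. Note that $v$ is totally real. The quadric has the standard marking $(v_Q,|z|^2)$.

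\begin{remark}\label{rem:stable}
Markings are stable in compact families. Suppose that $q'$ is $C^\infty$-close to $q$ near $V=v(S^k)$, after division by a nowhere vanishing function. The implicit function theorem moves $v$ to a nearby embedding $v'$ into $\{q'=0\}$. Along a totally real submanifold, the restriction of $d^c\psi$ records derivatives of $\psi$ in normal directions, and these may be prescribed freely. So a compactly supported, $C^2$-small change of $\psi$ makes $v'^*d^c\psi$ exact. Any two markings of $q'$ obtained in this way are joined by a short path.
\end{remark}

A \emph{normal field} along a totally real embedding $v$ is a vector field $\nu$ for which
\[
dv_\C\oplus\nu:(TS^k\otimes\C)\oplus\C\longrightarrow\C^{k+1}
\]
is an isomorphism. Comparing with the quadric, the pair $(v,\nu)$ defines a map $\gamma:S^k\to GL_{k+1}(\C)$. For a marking we take $dq(\nu)=1$, and then $\gamma$ represents $\gamma_v$. A path of marked polynomials that ends at the marked quadric therefore determines a filling of its initial sphere.

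\subsection{Deformation to the quadric}

\begin{prop}\label{prop:path}
Let $(v,\psi)$ be a marking of $q$ such that $v(S^k)$ is polynomially convex, and fix a filling of $v$. Then there is a path of marked polynomials of bounded degree from $(q,v,\psi)$ to $(q_Q,v_Q,|z|^2)$ which induces that filling.
\end{prop}

\begin{proof}
\emph{Step 1: moving the sphere.} We first construct a path $(v_s,\nu_s,\psi_s)$, for $s\in[0,1]$, between the given data and the standard data, with no hypersurface in between. Here $v_s$ is an embedding, $\nu_s$ is a normal field, $\psi_s$ is strictly plurisubharmonic, and $v_s^*d^c\psi_s$ is exact.

By Lemma \ref{lem:extend}, we may assume that $\psi=c|z|^2+c'$ outside a compact set. Interpolate linearly between $\psi$ and $c|z|^2+c'$, and move $v$ by the compactly supported Moser flow. This reduces us to an embedding that is exact and isotropic for the standard Liouville form. It lifts to an isotropic embedding into the contact manifold $\C^{k+1}\times\R$.

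The map $GL_{k+1}(\C)\to U$ is $(2k+2)$-connected. So the filling is induced by a homotopy from $\gamma$ to the constant map to the identity. This gives a homotopy of totally real monomorphisms $TS^k\to\C^{k+1}$ from $dv$ to $dv_Q$, together with normal fields. The space of totally real monomorphisms retracts onto that of isotropic monomorphisms. Gromov's parametric $h$-principle for isotropic immersions \cite{EM} realizes the homotopy by isotropic immersions into $\C^{k+1}\times\R$. The normal fields follow by homotopy lifting.

Project to $\C^{k+1}$. Pairs of points of $S^k$, together with the parameter $s$, form a manifold of dimension $2k+1<2k+2$. So after a generic perturbation by local contact flows, all the projections are embeddings. This gives the required path, and it induces the given filling.

\medskip
\emph{Step 2: peak functions.} Write $V_s=v_s(S^k)$. We may take $\nu_s$ orthogonal to $TV_s\otimes\C$ for the Levi form of $\psi_s$. Suppose for the moment that all the data are real analytic. Let $x$ range over a neighborhood of $S^k$ in the complex quadric. Then
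\[
\Phi_s(x,\tau)=v_s(x)+\tau\nu_s(x)
\]
is a biholomorphism from a neighborhood of $S^k\times\{0\}$ onto a neighborhood of $V_s$. Set $g_s=\tau\circ\Phi_s^{-1}$.

We seek a holomorphic function
\[
h_s\circ\Phi_s=h^0_s(x)+\tau h^1_s(x)+\tau^2h^2_s(x)
\]
such that $u_s=\psi_s-\real h_s$ vanishes to first order along $V_s$ and has positive definite normal Hessian.

On $S^k$, take the real part of $h_s^0$ to be $\psi_s\circ v_s$. For its imaginary part take a primitive of $\pm v_s^*d^c\psi_s$, which exists by exactness. With the correct sign, the Cauchy--Riemann equations make $du_s$ vanish on $TV_s\oplus iTV_s$. Take $h_s^1=2\,\partial\psi_s(\nu_s)$. Then $u_s$ and $du_s$ vanish along $V_s$.

At a point of $V_s$, write the Hessian of $u_s$ as $\mathcal L+\real \mathcal B$. Here $\mathcal L$ is a positive multiple of the Levi form of $\psi_s$, and $\mathcal B$ is complex bilinear and symmetric. Any $\xi\in TV_s$ lies in the kernel of the Hessian. It follows that $\mathcal B(\xi,\xi)$ has real part $-\mathcal L(\xi,\xi)$, and by orthogonality that $\mathcal B(\xi,\nu_s)=0$. Choose $h_s^2$ so that $\mathcal B(\nu_s,\nu_s)=0$. The value of the Hessian on $i\xi+\tau\nu_s$ is then
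\[
2\mathcal L(\xi,\xi)+|\tau|^2\mathcal L(\nu_s,\nu_s),
\]
which is positive unless $\xi=0$ and $\tau=0$.

For smooth data, the same recipe gives smooth functions $h^0_s,h^1_s,h^2_s$ on $S^k$. Approximate these, as well as $v_s$ and $\nu_s$, in the $C^\infty$ topology by maps that are holomorphic on a fixed neighborhood of $S^k$ and smooth in $s$. At $s=0$ keep $v_0$ inside $\{q=0\}$ and keep $dq(\nu_0)=1$, and do likewise at $s=1$. The $1$-jet of $u_s$ along $V_s$ is now $C^\infty$-small rather than zero. Remove it by a $C^2$-small change of $\psi_s$. This restores exactness, and the normal Hessian stays positive. By Remark \ref{rem:stable}, the small changes at the two ends are harmless.

\medskip
\emph{Step 3: polynomials along the path.} Choose a cutoff $\chi_s$ supported in a small tube around $V_s$ and equal to $1$ near $V_s$. By Step 2, there is a $c>0$, independent of $s$, such that $u_s\geq c$ on the support of $d\chi_s$. Choose a smaller tube $N_s=\Phi_s(N)$ on which $\chi_s=1$ and $u_s\leq c/2$. Choose a compact tube $K_s=\Phi_s(K)$ inside $N_s$.

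Since $V_0$ and $V_1$ are polynomially convex, we may take these tubes so small that $K_0$ and $K_1$ lie in polynomially convex compact sets on which $g_0,h_0$, respectively $g_1,h_1$, are holomorphic. The complexification of $V_0$ is $\{q=0\}$, so $q/g_0$ is holomorphic near $V_0$, and it equals $1$ on $V_0$. We may thus assume that $\log(q/g_0)$ is holomorphic on the first of these convex sets. Similarly, $\log (q_Q/g_1)$ is holomorphic on the second.

Let $B$ be a ball containing all the tubes, and let $j$ be a large integer. H\"ormander's estimate \cite{H}, with weight $2j\psi_s$, gives a solution of $\bar\partial a=g_se^{jh_s}\bar\partial\chi_s$ on $B$ with
\[
\int_B|a|^2e^{-2j\psi_s}\leq C\int_B|g_s\bar\partial\chi_s|^2e^{-2ju_s}\leq C'e^{-2jc}.
\]
The constants are independent of $j$ and $s$. On $N_s$ the function $a$ is holomorphic, and
\[
\int_{N_s}|ae^{-jh_s}|^2=\int_{N_s}|a|^2e^{-2j\psi_s}e^{2ju_s}\leq C'e^{-jc}.
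\]
Hence $ae^{-jh_s}\to0$ on $K_s$ as $j\to\infty$, uniformly in $s$. The function $\chi_sg_se^{jh_s}-a$ is holomorphic on $B$, so it is a locally uniform limit of polynomials. We conclude that, given $\epsilon>0$, there is a single $j$ such that for each $s$ some polynomial $f$ satisfies
\begin{equation}\label{eq:approx}
\sup_{K_s}\bigl|f/\mu_s-g_s\bigr|<\epsilon,\qquad\text{where }\mu_s=e^{jh_s}.
\end{equation}

\medskip
\emph{Step 4: the two ends.} Extend the family to $s\in[-1,2]$. Keep $v_s,\nu_s,\psi_s,g_s,K_s$ constant on each of the new intervals, and set
\[
\log\mu_s=\begin{cases}(1+s)jh_0-s\log(q/g_0),& s\in[-1,0],\\[2pt] (2-s)jh_1+(s-1)\log(q_Q/g_1),& s\in[1,2].\end{cases}
\]
On these intervals $\mu_sg_s$ is holomorphic near a polynomially convex set containing $K_s$. So \eqref{eq:approx} has a polynomial solution by the Oka--Weil theorem. At $s=-1$ and $s=2$, the polynomials $q$ and $q_Q$ are exact solutions.

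Condition \eqref{eq:approx} is convex in $f$ and open in $s$. A finite partition of unity on $[-1,2]$ therefore gives a smooth path of solutions $f_s$ of bounded degree, with $f_{-1}=q$ and $f_2=q_Q$.

Take $\epsilon$ small in terms of the data of Step 2, which do not involve $j$. The Cauchy estimates and Remark \ref{rem:stable} then provide markings of the $f_s$ close to $(v_s,\psi_s)$. Their normal fields are close to $\nu_s/\mu_s$. On the sphere, $\mu_s$ has a continuous logarithm which vanishes at both ends of the path. So the induced filling is the one from Step 1.
\end{proof}

\section{Pairs of pants}

\subsection{Two families of hypersurfaces}

Fix $m\geq2$, and let $(A,w)$ denote either of the pairs
\[
\bigl((\C^\times)^n,\ w_m\bigr),\qquad\bigl(\C^n,\ z_1^m+\cdots+z_n^m\bigr).
\]
We call them the \emph{pants family} and the \emph{Fermat family}. The second is needed only to run the induction. Let $\cP$ be the vector space of polynomials on $\C^n$ of degree less than $m$. Set
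\[
H_p=\{w+p=0\}\subset A,\qquad \Delta=\{p\in\cP\mid H_p\text{ is singular}\}.
\]

In the pants family, the exponents of $p$ lie in the interior of the Newton polytope of $w_m$. So in both families the closure of $H_p$ in a suitable smooth toric compactification meets the boundary strata transversely, in a locus independent of $p$. The standard plurisubharmonic exhaustion $\rho$ of $A$ therefore has no critical points on $H_p$ near infinity, uniformly for $p$ in a compact set \cite[\S4b]{Se2}. We truncate at a large level of $\rho$. Then the $H_p$, for $p\notin\Delta$, form a smooth family of framed Stein domains, and any potential on the truncation of $A$ gives potentials on all of them. In the pants family, $H_0=P_m$.

A \emph{vanishing path} is a path in $\cP$ that avoids $\Delta$ except at its endpoint, where it meets $\Delta$ transversely at a hypersurface with a single node. It determines a Lagrangian sphere, with a filling, in the initial hypersurface.

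\begin{lemma}\label{lem:words}
In the pants family, the spheres in $P_m$ determined by vanishing paths are exactly the words, up to Hamiltonian isotopy.
\end{lemma}

\begin{proof}
Elements of $\cP$ realize all $1$-jets at each point of $A$. So the pairs $(z,p)$ with $z$ a singular point of $H_p$ form an affine bundle over $A$, and $\Delta$ is an irreducible hypersurface. Critical points of $w_m+p$ cannot escape to infinity, so $\Delta$ is finite over the quotient of $\cP$ by the constants.

For a generic small $p_1$, the function $w_m+p_1$ has $(n+1)m^n$ nondegenerate critical points with distinct critical values. Its vanishing cycles are the $L_\alpha$. By the Zariski--van Kampen theorem, the meridians of $\Delta$ in the line $p_1+\C$ generate $\pi_1(\cP\setminus\Delta)$. Their monodromies are the twists $\tau_\alpha$, by Picard--Lefschetz theory \cite{Se}.

The hypersurfaces with a single node form a connected open subset of $\Delta$. Hence any vanishing path is homotopic, through vanishing paths, to a loop followed by one of the standard paths. Its sphere is thus a word. Conversely, every word comes from a path of this form.
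\end{proof}

\subsection{Vanishing cycles}

\begin{thm}\label{thm:vanishing}
Let $\Omega\subset\C^n$ be a polynomial domain, and let $V_1,\dots,V_r\subset\Omega$ be regular Lagrangian spheres with fillings. Choose either family, and let $m$ be sufficiently large. Then there are $p_0\in\cP\setminus\Delta$ and a homotopy of framed Weinstein domains from $\Omega$ to a subdomain of $H_{p_0}$ with the following property. Each $V_j$, with its filling, is carried to the sphere determined by a vanishing path starting at $p_0$.
\end{thm}

\begin{proof}
Let $q$ be the polynomial defining $\Omega$. By Lemma \ref{lem:convex}, each $V_j$ is carried to a polynomially convex sphere, which is exact and Lagrangian for some potential on $\Omega$. Extending this potential to $\C^n$ gives a marking $(v_j,\psi_j)$ of $q$. Proposition \ref{prop:path} gives a path of marked polynomials $q_{j,s}$ from $q$ to the quadric, inducing the given filling. Continue it by $\sum z_i^2-t$, with $t$ decreasing from $1$ to $0$.

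The domain $\Omega$ and all the marked spheres lie in the interior of one closed ball $B$. After an affine change of coordinates on $\C^n$, we may assume that $B\subset A$. By Lemma \ref{lem:extend}, the plurisubharmonic functions of the markings extend from $B$ to smooth families of potentials on the truncation of $A$.

Let $m$ exceed the degrees of all the $q_{j,s}$, and set
\[
p_{j,s}=Cq_{j,s}\in\cP,\qquad p_0=Cq .
\]
Inside $B$, the hypersurface $H_{p_{j,s}}$ is the zero set of $q_{j,s}+w/C$. As $C\to\infty$, this function converges to $q_{j,s}$. So for large $C$, Remark \ref{rem:stable} gives a family of exact Lagrangian spheres in $H_{p_{j,s}}\cap B$.

On the final segment, use the holomorphic Morse lemma to write
\[
\sum z_i^2+w/C=\sum y_i^2+t_0,
\]
with $y$ close to $z$ and $t_0$ small. Adjust the constant term by $t_0$, and use the real spheres in the coordinates $y$ with the potential $|y|^2$ near them. The path then ends at a node, and our spheres are its vanishing cycles.

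We have had no control over these hypersurfaces outside $B$. But $\Delta$ has real codimension two. So a small generic perturbation of $p_0$ and of the paths makes them vanishing paths, and the spheres persist by Remark \ref{rem:stable}.

Finally, $H_{p_0}$ contains a small deformation $\Omega'$ of $\Omega$. The Liouville field of each $\psi_j$ points outward along $\partial\Omega'$, and the same holds for convex combinations of the $\psi_j$. So $\Omega'$ is a Weinstein subdomain, and interpolation between the potentials takes place through structures for which it remains one. It follows that $V_j$ is carried to the initial sphere of the $j$th path. The framings and fillings agree, since all perturbations were small and the constant $C$ is positive.
\end{proof}

In the pants family, join $p_0$ to $0$ in the complement of $\Delta$ and apply Lemma \ref{lem:words}. This proves Theorem \ref{intro:vanishing}.

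\subsection{Presentations of framed Weinstein domains}

\begin{prop}\label{prop:induction}
Let $X=|F;V_1,\dots,V_r|$ be a framed Weinstein domain of dimension $2n\geq 2$, with all $V_j$ regular. Choose either family, and let $m$ be sufficiently large. Then $F$ is, up to framed homotopy, a subdomain of some $H_{p_0}$, in such a way that the $V_j$ and their fillings come from vanishing paths.
\end{prop}

\begin{proof}
We prove this together with the following auxiliary statement.
\begin{itemize}
\item[$(*_n)$] Every framed Weinstein domain of dimension $2n$ is, up to framed homotopy, a subdomain of a polynomial domain in $\C^{n+1}$.
\end{itemize}
The statement $(*_0)$ is clear, since a finite set is the set of roots of a polynomial.

Assume $(*_{n-1})$. The framing of $X$ induces a framing of $F$ and fillings of the $V_j$. Realize $F$ as a subdomain of a polynomial domain $\Omega\subset\C^n$. The $V_j$ remain regular in $\Omega$, and Theorem \ref{thm:vanishing} gives the proposition in dimension $2n$.

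It remains to deduce $(*_n)$. By Theorem \ref{thm:GP} and Lemma \ref{lem:regular}, any framed Weinstein domain of dimension $2n$ has the form $X=|F;V_1,\dots,V_r|$ with regular $V_j$. Apply what we just proved to the Fermat family.

Let $\Gamma\subset\C$ be the union of a central disc, $r$ disjoint radial arcs, and a small disc at the outer end of each arc. Define a continuous map $\Gamma\to\cP$ as follows. On the central disc it is constant with value $p_0$. On the $j$th arc it follows the $j$th vanishing path. On the $j$th small disc it is affine and meets $\Delta$ once, transversely, at the endpoint of that path.

By Mergelyan's theorem, this map is uniformly approximated by a polynomial map $t\mapsto p(t)$. Choose a thin closed neighborhood $U\simeq D^2$ of $\Gamma$. Then $p|_U$ meets $\Delta$ transversely at exactly $r$ points, and the radial paths to them are homotopic to the given vanishing paths. For large $R$, consider
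\[
Z=\bigl\{(z,t)\ \big|\ z_1^m+\cdots+z_n^m+p(t)(z)=0,\ |z|\leq R,\ t\in U\bigr\}\subset\C^{n+1}.
\]
Transversality shows that the hypersurface is smooth along $Z$, and that $t:Z\to U$ is a Stein Lefschetz fibration. The set $Z$ is polynomially convex. Smoothing its corners by a regularized maximum therefore yields a polynomial domain.

By Theorem \ref{thm:GP}, this domain is homotopic to $|H_{p_0};V_1,\dots,V_r|$. By Lemma \ref{lem:enlarge}, it contains $X$ as a subdomain. Its framing restricts to that of each fiber, so it induces the given framing of $F$ and the given fillings of the $V_j$. Hence it restricts to the framing of $X$. This proves $(*_n)$.
\end{proof}

\begin{thm}\label{thm:words}
Let $X$ be a framed Weinstein domain of dimension $2n\geq2$. For all large $m$, there are words $V_1,\dots,V_r\subset P_m$ such that
\[
X^+=|P_m;V_1,\dots,V_r|
\]
is obtained from $X$, up to homotopy, by attaching subcritical handles. The framing of $X$ extends to a framing of $X^+$ that restricts to the standard framing of $P_m$.

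Conversely, for any list of words, the framing of $P_m$ extends to $X^+$.
\end{thm}

\begin{proof}
Write $X=|F;V_1,\dots,V_r|$ with regular $V_j$, by Theorem \ref{thm:GP} and Lemma \ref{lem:regular}. Apply Proposition \ref{prop:induction} to the pants family, and identify $H_{p_0}$ with $P_m$ along a path in $\cP\setminus\Delta$. The $V_j$ become words by Lemma \ref{lem:words}, and Lemma \ref{lem:enlarge} gives the first assertion. The framing of $P_m$ and the fillings of the $V_j$ give the required framing of $X^+$.

Conversely, every word comes from a vanishing path, and so has a filling.
\end{proof}

\subsection{Mirror symmetry}

Now let $n\geq2$. A framing is in particular a stable polarization, and it determines grading and orientation data for the wrapped Fukaya category $\cW(X)$. By \cite[Theorem 1.4]{GPS3}, there is an equivalence $\cW(X)^{op}\simeq\mu\Sh^w(X)$. Then $\mu\Sh^\un(X)$ is the ind-completion, and $\mu\Sh(X)$ consists of the proper modules, by the duality theorem of \cite{N}. We suppress opposite categories. This is harmless: reversing the sign of the symplectic form preserves the class of framed Weinstein domains, and duality on $D_m$ preserves the Beilinson collection up to a common twist.

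We need two known results, and recall how they follow from the literature.

\begin{prop}\label{prop:fiber}
There is an equivalence $\cW(P_m)\simeq\Coh(D_m)$ under which the objects defined by words are, up to shift, exactly the objects of $\cS_m$.
\end{prop}

\begin{proof}
Stop $(\C^\times)^n$ at the fiber of $w_m$ at the end of a ray containing no critical value. Gammage--Shende \cite{GS}, using \cite{K} and \cite{GPS3}, identify the partially wrapped category with $\Coh(Y_m)$, the category $\cW(P_m)$ with $\Coh(D_m)$, and the cup functor with $i_*$.

Let $\zeta^{n+1}=1$. The locus where all $n+1$ monomials of $w_m$ lie in $\R_{>0}\,\zeta$ is a union of $m^n$ cotangent fibers of $(\C^\times)^n=T^*(S^1)^n$. Each contains one critical point, and is its thimble over the outward radial ray. The tailoring used in \cite{GS} multiplies monomials by nonnegative functions, so these cotangent fibers stay disjoint from the stop.

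By \cite[Theorem 1.1]{GPS3}, cotangent fibers corepresent stalks. The coherent-constructible correspondence takes these corepresentatives to Bondal's line bundles \cite{B, FH}. For $Y_m$ these form the Beilinson collection, up to a common twist. (Compare the direct computation of \cite{FU}.)

The vanishing cycle of a thimble is its image under an adjoint of the cup functor \cite{Sy}. The adjoints of $i_*$ agree with $i^*$ up to a line bundle and a shift. After composing the equivalence with a twist by a line bundle, a distinguished basis of vanishing cycles thus corresponds to the restriction of the Beilinson collection. Finally, Dehn twists act on compact Lagrangians as spherical twists \cite[Corollary 17.17]{Se}.
\end{proof}

The second result goes back to Seidel \cite{Se3} and Abouzaid--Seidel.

\begin{prop}\label{prop:total}
Let $X=|F;V_1,\dots,V_r|$ be framed. Then $\Mod\cW(X)$ is the category of one-sided twisted complexes $\bigoplus M_j\otimes V_j$ that are acyclic in $\Mod\cW(F)$.
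\end{prop}

\begin{proof}
Cut the base along $r$ disjoint arcs, each separating one critical value from the others. This gives a sectorial cover of $X$ with one central piece and $r$ outer pieces.

The central piece is the product of $F$ with a disc with $r$ stops. By the K\"unneth theorem of \cite{GPS2}, modules over its category are filtered objects
\[
0=E_0\to E_1\to\cdots\to E_r,\qquad E_r=0,
\]
in $\Mod\cW(F)$. The restrictions to the $r$ arcs are the graded pieces. This is the $A_{r-1}$-quiver model of a vertex used in \cite{N}.

The category of the $j$th outer piece is $\Perf\C$, generated by the thimble \cite{GPS2}. Its restriction to the arc sends $M_j$ to $M_j\otimes V_j$, up to shift \cite{Sy}.

By sectorial descent \cite{GPS2}, a module over $\cW(X)$ is therefore a filtered object with $E_r=0$, together with identifications $E_j/E_{j-1}\simeq M_j\otimes V_j$. This is an acyclic one-sided twisted complex.
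\end{proof}

We can now prove the classification.

\begin{thm}\label{thm:mirror}
Let $n\geq2$, and let $X$ be a framed Weinstein domain of dimension $2n$. For all large $m$, there is a list $S_\bullet$ in $\cS_m$ with equivalences
\[
\mu\Sh^\un(X)\simeq \cT^\un(S_\bullet),\qquad
\mu\Sh^w(X)\simeq \cT^w(S_\bullet),\qquad
\mu\Sh(X)\simeq \cT(S_\bullet).
\]
Conversely, for each $m\geq 2$ and each list $S_\bullet$ in $\cS_m$, these equivalences hold for some framed Weinstein domain of dimension $2n$.
\end{thm}

\begin{proof}
Take $X^+=|P_m;V_1,\dots,V_r|$ as in Theorem \ref{thm:words}. Viterbo restriction to a Weinstein subdomain is the quotient by the cocores of the critical handles outside it \cite[Proposition 11.2]{GPS2}. There are no such handles here, and the framings agree. So $\cW(X^+)\simeq\cW(X)$.

Let $S_j\in\cS_m$ correspond to $V_j$ under Proposition \ref{prop:fiber}. A twisted complex of the $S_j$ is acyclic as an ind-coherent sheaf if and only if it is acyclic as a quasi-coherent sheaf, because the $S_j$ are perfect. Proposition \ref{prop:total} thus gives the first equivalence. Passing to compact objects gives the second, and Lemma \ref{lem:quotient} gives the third.

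Conversely, Proposition \ref{prop:fiber} realizes any list in $\cS_m$ by words, up to shifts, and shifts do not change the three categories. The total space of these words is framed by Theorem \ref{thm:words}, and the same argument applies to it.
\end{proof}

\begin{remark}
The proof also determines the infinitesimal theory. Suppose we are given a Lefschetz fibration with regular vanishing cycles on a framed Weinstein domain, for instance a Stein Lefschetz fibration. Proposition \ref{prop:induction} applies to this particular fibration. The compact Fukaya category of the fiber embeds fully faithfully into that of $P_m$. So the directed category of vanishing cycles is $\cA(S_\bullet)$ for a list in some $\cS_m$.
\end{remark}

\begin{example}
Let $S_\bullet$ be the restriction of the Beilinson collection. Then $\Perf\cA\simeq\Coh(Y_m)$, and the modules $N_j$ generate the sheaves supported on $D_m$. So $\cT^w(S_\bullet)$ is the category of coherent sheaves on the open torus, and $X=T^*(S^1)^n$.

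For the list $(\cO,\cO)$, the domain is $D^*S^n$ with subcritical handles attached. Its wrapped category is the quotient of modules over a graded Kronecker quiver that inverts one of the two arrows.
\end{example}

\begin{thebibliography}{AGEN}

\bibitem[AGEN]{AGEN} D. \'Alvarez-Gavela, Y. Eliashberg, D. Nadler, \emph{Positive arborealization of polarized Weinstein manifolds}, arXiv:2011.08962.

\bibitem[AGM]{AGM} D. Auroux, D. Gayet, J.-P. Mohsen, \emph{Symplectic hypersurfaces in the complement of an isotropic submanifold}, Math. Ann. 321 (2001).

\bibitem[AMP]{AMP} D. Auroux, V. Mu\~noz, F. Presas, \emph{Lagrangian submanifolds and Lefschetz pencils}, J. Symplectic Geom. 3 (2005).

\bibitem[AO]{AO} S. Akbulut, B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001).

\bibitem[B]{B} A. Bondal, \emph{Derived categories of toric varieties}, Oberwolfach Rep. 3 (2006).

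\bibitem[CE]{CE} K. Cieliebak, Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem[CM]{CM} R. Casals, E. Murphy, \emph{Legendrian fronts for affine varieties}, Duke Math. J. 168 (2019).

\bibitem[D]{D} S. K. Donaldson, \emph{Polynomials, vanishing cycles and Floer homology}, in Mathematics: frontiers and perspectives, AMS, 2000.

\bibitem[DLS]{DLS} J.-P. Demailly, L. Lempert, B. Shiffman, \emph{Algebraic approximations of holomorphic maps from Stein domains to projective manifolds}, Duke Math. J. 76 (1994).

\bibitem[DS]{DS} J. Duval, N. Sibony, \emph{Polynomial convexity, rational convexity, and currents}, Duke Math. J. 79 (1995).

\bibitem[EGL]{EGL} Y. Eliashberg, S. Ganatra, O. Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).

\bibitem[EM]{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, AMS, 2002.

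\bibitem[FH]{FH} D. Favero, J. Huang, \emph{Homotopy path algebras}, Selecta Math. (2025).

\bibitem[FU]{FU} M. Futaki, K. Ueda, \emph{Tropical coamoeba and torus-equivariant homological mirror symmetry for the projective space}, Comm. Math. Phys. 332 (2014).

\bibitem[Ga]{Ga} D. Gayet, \emph{Systoles and Lagrangians of random complex algebraic hypersurfaces}, J. Eur. Math. Soc. (2023).

\bibitem[GP]{GP} E. Giroux, J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).

\bibitem[GPS2]{GPS2} S. Ganatra, J. Pardon, V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem[GPS3]{GPS3} S. Ganatra, J. Pardon, V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

\bibitem[GS]{GS} B. Gammage, V. Shende, \emph{Mirror symmetry for very affine hypersurfaces}, Acta Math. 229 (2022).

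\bibitem[H]{H} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

\bibitem[K]{K} T. Kuwagaki, \emph{The nonequivariant coherent-constructible correspondence for toric stacks}, Duke Math. J. 169 (2020).

\bibitem[L]{L} O. Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020).

\bibitem[LoP]{LoP} A. Loi, R. Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. 143 (2001).

\bibitem[LP]{LP} Y. Lekili, A. Polishchuk, \emph{Homological mirror symmetry for higher-dimensional pairs of pants}, Compos. Math. 156 (2020).

\bibitem[N]{N} D. Nadler, \emph{Wrapped microlocal sheaves on pairs of pants}, arXiv:1604.00114.

\bibitem[PS]{PS} P. Portilla Cuadrado, N. Salter, \emph{Vanishing cycles, plane curve singularities and framed mapping class groups}, Geom. Topol. 25 (2021).

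\bibitem[R]{R} L. Rudolph, \emph{Algebraic functions and closed braids}, Topology 22 (1983).

\bibitem[Se]{Se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[Se2]{Se2} P. Seidel, \emph{A biased view of symplectic cohomology}, in Current developments in mathematics 2006, International Press, 2008.

\bibitem[Se3]{Se3} P. Seidel, \emph{Symplectic homology as Hochschild homology}, Proc. Sympos. Pure Math. 80 (2009).

\bibitem[Sy]{Sy} Z. Sylvan, \emph{Orlov and Viterbo functors in partially wrapped Fukaya categories}, arXiv:1908.02317.

\end{thebibliography}

\end{document}
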